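\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\P{\mathbb P_{\mathbb C}}
\def\A{\mathcal A}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lip}{Lip}

\title[Stability and rigidity of complex Kleinian groups]{Structural stability and topological rigidity\\ of complex Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 37C20, 37C85; Secondary 22E40, 30F40, 32H50}

\begin{document}

\begin{abstract}
We determine which projective actions of a finitely generated free group on $\P^n$ are $C^1$-structurally stable. They are the Anosov ones for which no point lies on more than $n$ limit hyperplanes, counted with multiplicity. The conjugacy is defined on the whole of $\P^n$. It follows that a non-empty open set of groups, among which the Zariski dense ones are dense, act topologically as the $n$-th symmetric power of a classical Schottky group. In dimension two we prove that the opposite happens as soon as the critical exponent exceeds $2$: a Zariski dense free Anosov group is then determined, among such groups, by the topological type of its action on $\P^2$, up to projective transformations and complex conjugation. This hypothesis holds on a non-empty open set in every rank, and the bound $2$ is sharp.
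\end{abstract}

\maketitle

\section*{Introduction}

Any two Schottky groups of the same rank are conjugate by a homeomorphism of the Riemann sphere \cite{Chu}, and Sullivan proved in \cite{Sul} that they are the only structurally stable free groups in $\PSL(2,\C)$. This is one of the basic entries of his dictionary between Kleinian groups and holomorphic dynamics.

Barrera, Cano, Navarrete and Seade classified the purely parabolic discrete subgroups of $\PSL(3,\C)$ as a step towards such a dictionary in complex dimension two \cite{BCNS}. They have since compared the various limit sets and studied open families of groups of Schottky type \cite{BCNS2}, while Dang, Kapovich, Lyubich and Zhao have developed the equidistribution theory for Anosov groups \cite{DKLZ}. In this work we supply the entry on structural stability, for free groups and in all dimensions.

An Anosov group is stable on its limit set in the flag manifold \cite{Sul,KKL}, and the compact quotients of its domains of discontinuity keep their topology under deformation \cite{GW}. These results do not describe the action on $\P^n$. There each limit point carries a hyperplane, the hyperplanes cross each other, and the dynamics along them is of saddle type. In dimension two their union is the complement of the equicontinuity region, and it is the Kulkarni limit set whenever the latter contains three lines in general position \cite[Theorem 2]{BCNS2}. We show that stability is decided by the way these hyperplanes cross.

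Let $F$ be a free group of rank $r\ge2$ with a fixed basis, and let $\rho:F\to\PSL(n+1,\C)$ be any representation. We say that $\rho$ is \emph{$C^1$-structurally stable} if for every $\varepsilon>0$, every action $g$ of $F$ on $\P^n$ whose generators are sufficiently $C^1$-close to those of $\rho$ satisfies
\[
h\circ\rho(w)=g(w)\circ h\qquad(w\in F)
\]
for some homeomorphism $h$ of $\P^n$ that is $\varepsilon$-close to the identity.

Anosov will always mean Borel Anosov (Definition \ref{d:anosov}). An Anosov representation assigns to each $\xi\in\partial F$ a flag $H^1(\xi)\supset\dots\supset H^n(\xi)$, indexed by codimension. Let $m(x,\xi)$ be the largest $j$ such that $x\in H^j(\xi)$, with $m(x,\xi)=0$ if $x\notin H^1(\xi)$. We call $\rho$ \emph{hyperconvex} if it is Anosov and
\[
\sum_{\xi\in\partial F}m(x,\xi)\le n\qquad\text{for every }x\in\P^n .
\]
This is Labourie's direct sum condition \cite{Lab} for the dual flags; related conditions over $\C$ are studied in \cite{PSW,FPV}. For $n=1$ it holds automatically. For $n=2$ it says that no three limit lines are concurrent.

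We prove:

\begin{theorem}\label{t:main}
A representation $\rho:F\to\PSL(n+1,\C)$ is $C^1$-structurally stable on $\P^n$ if and only if it is hyperconvex.
\end{theorem}

Concerning projective deformations we have:

\begin{theorem}\label{t:model}
\begin{enumerate}
\item The hyperconvex representations form an open set, and any two in the same connected component are topologically conjugate on $\P^n$.
\item Let $\jmath$ be a Schottky group with region of discontinuity $\Omega$. Every representation in the component of $\Sym^n\jmath$ is topologically conjugate to the action of $\jmath$ on $\Sym^n(\P^1)$, and the conjugacy carries the complement of the limit hyperplanes onto $\Sym^n(\Omega)$.
\item Let $\mathcal S$ be a component of the set of Anosov representations that contains a hyperconvex one. Then $\rho\in\mathcal S$ is topologically conjugate to all nearby representations if and only if it is hyperconvex.
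\end{enumerate}
\end{theorem}

Large limit sets behave in the opposite way. For $n=2$ let $\sigma_1\ge\sigma_2\ge\sigma_3$ denote singular values, and let $\delta(\rho)$ be the critical exponent of the series $\sum_{w\in F}(\sigma_3/\sigma_2)(\rho(w))^s$. Zariski density refers to the structure of real algebraic group.

\begin{theorem}\label{t:rigid}
Let $\rho,\rho':F\to\PSL(3,\C)$ be Zariski dense Anosov representations with $\delta(\rho)>2$. If their actions on $\P^2$ are topologically conjugate, then $\rho'$ is conjugate in $\PSL(3,\C)$ to $\rho$ or to its complex conjugate.
\end{theorem}

\begin{corollary}\label{c:open}
In every rank $r\ge2$ there is a non-empty open set of Anosov complex Kleinian groups in $\PSL(3,\C)$ with $\delta>2$. None of them is topologically conjugate to all nearby representations. Theorem \ref{t:rigid} fails if $2$ is replaced by any smaller number.
\end{corollary}

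Thus in dimension two, hyperbolicity does not imply stability, and stability is not even dense among the hyperbolic groups.

Theorem \ref{t:main} is the counterpart of the theorems of Robbin \cite{Rob}, Robinson \cite{Robs} and Ma\~n\'e \cite{Man} for a single diffeomorphism. A form of Axiom A for the suspension of an Anosov action was proved in \cite{DKLZ}, and hyperconvexity plays the part of strong transversality. From Robbin we take the plan of inverting the linearized equation and proving injectivity with a dynamical metric. The new difficulty is that an orbit is a tree, so exponentially many terms contribute to the inverse; we show that hyperconvexity allows one to discard all but subexponentially many. The converse uses Franks' perturbation lemma \cite{Fra}. Theorem \ref{t:rigid} combines a modulus in the spirit of Palis \cite{Pal}, attached to three concurrent lines, with a packing argument and Benoist's theorem on limit cones, which we use as in \cite{DK}.

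We treat only free groups. We do not decide whether stability under projective perturbations alone forces the Anosov property, which is close to a question raised in \cite{BPS}; see \cite{Tso} for recent work on it.

\section{Preliminaries}

Write $X=\P^n$ and give $\C^{n+1}$ its standard Hermitian product. We use the same letter for a point of $X$ and a unit vector spanning it, and for a subspace and its projectivization. We set $d(x,y)=\|x\wedge y\|$, so that $d(x,H)$ is the Euclidean distance from $x$ to the subspace $H$. A vector $v$ represents a tangent vector at $y$ of norm $\|v\wedge y\|$, whose image under a matrix $g$ has norm
\begin{equation}\label{e:der}
\|gv\wedge gy\|/\|gy\|^2 .
\end{equation}

Let $S^+$ be the basis of $F$ and let $S$ consist of its elements and their inverses. The boundary $\partial F$ is the space of infinite reduced words, $[w]$ is the set of those beginning with $w$, and $w^\infty$ is the attracting fixed point of $w\neq1$. The points $w^\infty$ are dense. We lift $\rho$ to $\SL(n+1,\C)$ and write $w$ for $\rho(w)$. Let
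\[
\tau_0(w)\ge\dots\ge\tau_n(w)
\]
be the singular values of $w^{-1}$, and let $U_k(w)$ be the span of the $k$ longest axes of the image of the unit ball under $w$. The letter $C$ denotes constants that may change from line to line, and $\asymp$ means equality up to bounded factors.

\begin{definition}\label{d:anosov}
The representation $\rho$ is \emph{Anosov} if there are $C,a>0$ such that $\tau_{j+1}(w)/\tau_j(w)\le Ce^{-a|w|}$ for all $w\in F$ and $0\le j<n$.
\end{definition}

\begin{theorem}[See \cite{GW,BPS}]\label{t:flags}
The Anosov representations form an open set. Each has a continuous equivariant family of flags $H^1(\xi)\supset\dots\supset H^n(\xi)$, with $H^j(\xi)$ of codimension $j$, such that:
\begin{enumerate}
\item $H^j(\xi)\oplus H^{n+1-j}(\eta)=\C^{n+1}$ if $\xi\ne\eta$;
\item $U_{n+1-j}(w)$ is within $Ce^{-a|w|}$ of $H^j(\xi)$ if $\xi\in[w]$;
\item each $w\ne1$ has eigenvalues of distinct moduli, and $H^j(w^\infty)$ is the sum of the eigenlines of the $n+1-j$ largest ones.
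\end{enumerate}
The constants are locally uniform in $\rho$, and the flags are continuous in $(\rho,\xi)$.
\end{theorem}

By (3) and density, $H^j(\xi)$ is holomorphic in $\rho$. We put $H^0(\xi)=\C^{n+1}$ and $H^{n+1}(\xi)=0$.

\begin{theorem}[See \cite{KP}]\label{t:KP}
Suppose there is $\varepsilon>0$ such that, for every cyclically reduced $w\neq1$, the moduli of consecutive eigenvalues of $w$ have ratio at least $e^{\varepsilon|w|}$. Then $\rho$ is Anosov.
\end{theorem}

In the rest of this section $\rho$ is Anosov.

\begin{lemma}\label{l:est}
There is $C$, locally uniform in $\rho$, such that for $w\neq1$, $\xi\in[w]$, $\eta\in[w^{-1}]$, $y\in X$ and $0\le j\le n$:
\begin{enumerate}
\item[(a)] $\|w^{-1}v\|\le C\tau_j(w)\|v\|$ for $v\in H^j(\xi)$.
\item[(b)] $\|\ell\circ w\|\le C\|\ell\|/\tau_j(w)$ for every linear form $\ell$ vanishing on $H^{j+1}(\xi)$. Hence $\|w^{-1}y\|\ge C^{-1}\tau_j(w)\,d(y,H^{j+1}(\xi))$.
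\item[(c)] $d(wy,H^1(\xi))\le C\,d(y,H^1(w^{-1}\xi))$.
\item[(d)] $d(w^{-1}y,H^{n-j}(\eta))\le Ce^{-a|w|}/d(y,H^{j+1}(\xi))$.
\item[(e)] The derivative of $w^{-1}$ at $y$ has norm at most $Ce^{-a|w|}/d(y,H^1(\xi))^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The words $\xi'=w^{-1}\xi$ and $\eta$ have different first letters, so their flags are uniformly transverse. By Theorem \ref{t:flags}(2), for long $w$ the flag of $\xi'$ is uniformly transverse to the flag $U_\bullet(w^{-1})$. So a vector $z\in H^j(\xi')$ has a component of norm $\asymp\|z\|$ orthogonal to $U_j(w^{-1})$, whence $\|wz\|\ge C^{-1}\|z\|/\tau_j(w)$. Likewise a form $\ell'$ vanishing on $H^{j+1}(\xi')$ has norm $\asymp\|\ell'\|$ on $U_{j+1}(w^{-1})$, whence $\|\ell'\circ w^{-1}\|\ge C^{-1}\tau_j(w)\|\ell'\|$. The short words are absorbed in $C$. This gives (a) and (b), the last assertion because $\ell(y)=(\ell\circ w)(w^{-1}y)$.

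Item (c) follows from (b) with $j=0$ and $\|wy\|\ge1/\tau_0(w)$. For $j<n$ the vector $w^{-1}y$ is within $\tau_{j+1}(w)$ of $U_{j+1}(w^{-1})$, so (b) and Theorem \ref{t:flags}(2) give (d), which is trivial for $j=n$. By \eqref{e:der} the derivative in (e) is at most $\tau_0(w)\tau_1(w)/\|w^{-1}y\|^2$, and (b) applies.
\end{proof}

Since $\|\ell\circ w\|\ge\|\ell\|/\tau_0(w)$ for every $\ell$, we get
\begin{equation}\label{e:form}
\|\ell\circ w\|\asymp\|\ell\|/\tau_0(w)\qquad\text{if }\ker\ell=H^1(\xi),\ \xi\in[w].
\end{equation}
Applying this to $u$, $v$ and $uv$ gives
\begin{equation}\label{e:mult}
\tau_0(uv)\asymp\tau_0(u)\tau_0(v)\qquad\text{if the product }uv\text{ is reduced}.
\end{equation}

\begin{lemma}\label{l:indep}
The representation $\rho$ is hyperconvex if and only if the annihilators of $H^{j_1}(\xi_1),\dots,H^{j_p}(\xi_p)$ are in direct sum whenever the $\xi_i$ are distinct and $\sum j_i\le n+1$.
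\end{lemma}

\begin{proof}
If they are not in direct sum, add further points with $j=1$ until $\sum j_i=n+1$. The subspaces then have a common point $x$, and $\sum_\xi m(x,\xi)\ge n+1$. Conversely, given such an $x$, choose $j_i\le m(x,\xi_i)$ with sum $n+1$. The annihilators all lie in the annihilator of $x$, which has dimension $n$.
\end{proof}

\begin{lemma}\label{l:inv}
A homeomorphism of $X$ conjugating two Anosov representations carries each $H^j(\xi)$ onto the corresponding subspace of the other one.
\end{lemma}

\begin{proof}
For $w\ne1$, the basins of the fixed points of $w^{-1}$ are cells of complex dimensions $0,\dots,n$, and $H^j(w^\infty)$ is the union of those of dimension at most $n-j$. A conjugacy preserves basins and dimensions. The general case follows by density.
\end{proof}

Now let $n=2$. Set
\[
\phi(w)=\log\frac{\tau_0(w)}{\tau_1(w)}=2\log\tau_0(w)-\log\tau_0(w^{-1}),
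\]
so that $\delta(\rho)$ is the critical exponent of $\sum e^{-s\phi(w)}$. By \eqref{e:mult} there is $C_0$, locally uniform in $\rho$, such that
\begin{equation}\label{e:add}
|\phi(uv)-\phi(u)-\phi(v)|\le C_0\qquad\text{if }uv\text{ is reduced}.
\end{equation}

\begin{definition}
A \emph{block} is a non-empty set $\A$ of reduced words of equal length, with a common first letter and a common last letter that are not inverse to each other.
\end{definition}

Products of elements of a block are reduced, and distinct products are distinct words. Thus $\sum_{\A}e^{-s(\phi+C_0)}>1$ implies $\delta(\rho)\ge s$. Conversely, if $\delta(\rho)>s>0$, the sums of $e^{-s\phi}$ over words of given length and given first and last letters are unbounded, and appending a letter produces a block satisfying this inequality. Hence $\delta$ is lower semicontinuous.

\section{Two families of examples}\label{s:ex}

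\subsection{Veronese groups}\label{s:ver}
Let $\jmath:F\to\SL(2,\C)$ be a Schottky representation, and identify $\partial F$ with its limit set. The Anosov representation $\Sym^n\jmath$ acts on $X=\Sym^n(\P^1)$, the space of effective divisors of degree $n$. The subspace $H^j(\xi)$ consists of the divisors containing $\xi$ at least $j$ times. So $m(x,\xi)$ is the multiplicity of $\xi$ in $x$, and $\Sym^n\jmath$ is hyperconvex.

For $n=2$ we have $\phi(w)=2\log\|\jmath(w)\|$, so $\delta(\Sym^2\jmath)$ is the Hausdorff dimension of the limit set of $\jmath$. In every rank this can be arbitrarily close to $2$. Indeed, the boundary of Schottky space contains geometrically infinite groups \cite{Chu}, their limit sets have dimension two, and the dimension is lower semicontinuous \cite{BJ}.

\subsection{Twisted groups}\label{s:tw}
Write $S^+=\{t_1,\dots,t_r\}$ and take a Schottky representation with $\jmath(t_1)=\operatorname{diag}(\lambda,\lambda^{-1})$, $\lambda>1$. Replace $\jmath(t_2),\dots,\jmath(t_r)$ by high powers. Applying \eqref{e:mult} for the original Schottky group to the syllables of a word, we get
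\[
\log\|\jmath(w)\|\ge|w|_1\log\lambda+(|w|-|w|_1)-C,
\]
where $|w|_1$ counts the letters $t_1^{\pm1}$. For $0<\theta<1$ let $\chi$ be the character with $\chi(t_1)=\lambda^{\theta/3}$ and $\chi(t_i)=1$ for $i>1$. Put $\rho_\theta=\chi\jmath\oplus\chi^{-2}$.

\begin{lemma}\label{l:tw}
The representation $\rho_\theta$ is Anosov, and $\delta(\rho_\theta)>2$ for $\theta$ close to $1$. All representations near $\rho_\theta$ are complex Kleinian.
\end{lemma}

\begin{proof}
The singular values are $\chi\|\jmath\|$, $\chi^{-2}$ and $\chi/\|\jmath\|$. The logarithms of their consecutive ratios are $\log\|\jmath\|\pm3\log\chi$, and both grow linearly in $|w|$. So $\rho_\theta$ is Anosov. For a long word $w=t_1^{k_1}t_2\cdots t_1^{k_p}t_2$ with all $k_i>0$,
\[
\phi(w)\le\sum_i\big((1-\theta)k_i\log\lambda+\log\|\jmath(t_2)\|\big).
\]
If $\theta$ is close to $1$, then $\sum_{k\geq1}\lambda^{-3(1-\theta)k}\|\jmath(t_2)\|^{-3}>1$, so $\delta(\rho_\theta)\ge3$.

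The limit lines of $\rho_\theta$ join the global fixed point to the limit set of $\jmath$, so their union is not the whole plane. The same holds for nearby representations. By Lemma \ref{l:est}(d) with $j=0$, the orbit of a compact set disjoint from the limit lines accumulates only at the points $H^2(\eta)$. Hence the action on the complement of the limit lines is properly discontinuous.
\end{proof}

\section{Hyperconvex groups are structurally stable}\label{s:suff}

Throughout this section $\rho$ is hyperconvex. For $w\ne1$ and $t\in S$ define the compact sets
\[
K_w=\bigcup_{\xi\in[w]}H^1(\xi),\qquad B_t=\bigcup_{s\in S\setminus\{t\}}K_s=tK_{t^{-1}} .
\]
We denote by $t(w)$ the first letter of $w^{-1}$.

\subsection{Contracted directions}
Let $E_t(y)$ be the tangent space at $y$ of the projective subspace $\bigcap_{\xi\in[t]}H^{m(y,\xi)}(\xi)$. It is all of $T_yX$ if $y\notin K_t$. By Lemma \ref{l:indep},
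\begin{equation}\label{e:split}
E_t(y)+dt\big(E_{t^{-1}}(t^{-1}y)\big)=T_yX .
\end{equation}

\begin{lemma}\label{l:decay}
For each $y$ there is $C(y)$ such that, for every reduced word $w$ beginning with $t$, the derivative of $w^{-1}$ has norm at most $C(y)e^{-a|w|}$ on $E_t(y)$.
\end{lemma}

\begin{proof}
Call $\xi\in[t]$ special if $m(y,\xi)>0$. There are at most $n$ special points.

First let $w$ be a prefix of a special $\xi$, and put $m=m(y,\xi)$. If $m=n$, then $E_t(y)=0$. Otherwise $H^m(\xi)=\C y\oplus H^{m+1}(\xi)$, so the elements of $E_t(y)$ are represented by vectors $v\in H^{m+1}(\xi)$. Lemma \ref{l:est}(a),(b) gives
\[
\|w^{-1}v\|/\|w^{-1}y\|\le C(y)\|v\|\,\tau_{m+1}(w)/\tau_m(w),
\]
and the bound follows from \eqref{e:der}.

Any other word is a reduced product $w=uv$, where $u$ is empty or a prefix of a special point, $v$ begins with a letter $s$, and no special point begins with $us$. Then $u^{-1}y\notin K_s$. We claim that $d(u^{-1}y,K_s)$ is bounded below by a positive number depending only on $y$. The lemma then follows from the first case and Lemma \ref{l:est}(e) applied to $v$.

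If the claim fails, there are a letter $s$ and prefixes $u_k$ of a special $\xi$, with $|u_k|\to\infty$, such that $u_k^{-1}y\to z\in K_s$. Choose $\eta_k\in[u_k^{-1}]$. We may assume $u_k^{-1}\xi\to\xi'$ and $\eta_k\to\eta$. The letter $s$ and the first letters of $\xi'$ and $\eta$ are pairwise distinct. With $m=m(y,\xi)$ we have $z\in H^m(\xi')$, and $z\in H^{n-m}(\eta)$ by Lemma \ref{l:est}(d). So the multiplicities of $z$ add up to at least $1+m+(n-m)$, contradicting hyperconvexity.
\end{proof}

\subsection{Counting branches}
Fix $\kappa>1$ with $\kappa^2<e^a$, and let $\Lambda\ge1$ be a Lipschitz constant for all elements of $S$. For $\gamma>0$ put
\[
Z_t=\{y\in X: d(y,B_t)\le\Lambda^2d(y,K_t)+\gamma\}.
\]

\begin{lemma}\label{l:count}
There are $\gamma>0$ and $C_1$ such that, for all $x\in X$ and $M\ge1$,
\[
\#\{w:|w|=M,\ w^{-1}x\in Z_{t(w)}\}\le C_1\kappa^M .
\]
\end{lemma}

\begin{proof}
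Choose $L$ with $n\le\kappa^L$. Each point lies in at most $n$ of the sets $K_u$ with $|u|=L$. By compactness there is $\gamma_0>0$ such that each point is within $\gamma_0$ of at most $n$ of them.

Let $y=w^{-1}x\in Z_t$ with $t=t(w)$, and write $w=uv$ as a reduced product with $v\neq1$, so that $u^{-1}x=vy$. Either $d(y,B_t)\le2\gamma$ or $d(y,K_t)\ge\gamma/\Lambda^2$. In the first case $y$ is $2\gamma$-close to some $H^1(\xi')$ with $v\xi'$ reduced, and Lemma \ref{l:est}(c) gives $d(vy,K_v)\le2C\gamma$. Fix $\gamma$ with $2C\gamma\le\gamma_0$. In the second case we apply Lemma \ref{l:est}(d), with $j=0$, to the word $v^{-1}$, which begins with $t$. It gives $d(vy,K_v)\le C\Lambda^2e^{-a|v|}/\gamma$.

So there is $L_1\ge L$ such that $d(u^{-1}x,K_v)\le\gamma_0$ whenever $|v|\ge L_1$. Given $u$, there are then at most $n$ choices for the next $L$ letters of $w$. The number of words is at most $(2r)^{L_1}n^{M/L}$.
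\end{proof}

\subsection{The linearized equation}
For a vector field $V$ put $(w_*V)(x)=dw(V(w^{-1}x))$. Fields of endomorphisms of $TX$ are pushed forward by conjugation. An \emph{edge field} is a family $u=(u_t)_{t\in S}$ of continuous vector fields with $u_t=-t_*u_{t^{-1}}$. Every continuous vector field $V$ defines an edge field
\[
(DV)_t=t_*V-V .
\]
Embed $X$ isometrically in a Euclidean space, so that vector fields become vector valued functions. Following \cite{Rob}, set
\[
d_F(x,y)=\sup_{w\in F}|wx-wy|,\qquad \Lip V=\sup_{x\ne y}\frac{|V(x)-V(y)|}{d_F(x,y)} .
\]
We write $\|V\|$ for the supremum norm. For edge fields we take the maximum over $t\in S$ in both quantities.

\begin{lemma}\label{l:proj}
For every $\varepsilon>0$ there are smooth fields of endomorphisms $\Pi_{t,M}$, for $t\in S$ and $M\ge1$, only finitely many of them non-zero, such that:
\begin{enumerate}
\item $\sum_M(\Pi_{t,M}+t_*\Pi_{t^{-1},M})=I$;
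\item $\Pi_{t,M}$ vanishes outside $Z_t$;
\item $\|d(v^{-1})\circ\Pi_{t,M}\|\le\varepsilon\kappa^{-2M}$ everywhere, for each reduced word $v$ of length $M$ or $M+1$ beginning with $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t\in S^+$ and $y\in X$. We define a smooth field $\Pi$ near $y$ as follows.
\begin{itemize}
\item If $d(y,K_t)<d(y,B_t)$, take $\Pi\equiv0$.
\item If $d(y,B_t)\le d(y,K_t)$ and $y\notin K_t$, take $\Pi\equiv I$.
\item Otherwise $y\in K_t\cap B_t$. Using \eqref{e:split}, take $\Pi$ such that $\Pi(y)$ has image in $E_t(y)$ and $I-\Pi(y)$ has image in $dt(E_{t^{-1}}(t^{-1}y))$.
\end{itemize}
These two conditions on the images hold in the first two cases as well. Put $\Pi'=(t^{-1})_*(I-\Pi)$, which is defined near $t^{-1}y$.

If $\Pi\not\equiv0$, then $d(y,B_t)\le d(y,K_t)$, so $y$ is interior to $Z_t$. If $\Pi'\not\equiv0$, then $d(y,K_t)\le d(y,B_t)$. Since $t^{-1}K_t=B_{t^{-1}}$ and $t^{-1}B_t=K_{t^{-1}}$, the point $t^{-1}y$ is then interior to $Z_{t^{-1}}$.

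By Lemma \ref{l:decay} and $\kappa^2<e^a$, there is $M=M(y)$ for which (3) holds strictly for $\Pi$ at $y$, and for $\Pi'$ at $t^{-1}y$ with $t^{-1}$ in place of $t$. Only finitely many words are involved, so (2) and (3) hold on a neighbourhood of $y$ and on its image under $t^{-1}$.

Take a finite partition of unity $(\beta_i)$ subordinate to these neighbourhoods, with corresponding data $\Pi_i,M_i$. Set
\[
\Pi_{t,M}=\sum_{M_i=M}\beta_i\Pi_i,\qquad \Pi_{t^{-1},M}=(t^{-1})_*\sum_{M_i=M}\beta_i(I-\Pi_i).\qedhere
\]
\end{proof}

\begin{proposition}\label{p:inverse}
There are a linear operator $R$, from edge fields to continuous vector fields, and a constant $C_2$ such that
\[
DRu=u,\qquad\|Ru\|\le C_2\|u\|,\qquad\Lip Ru\le C_2(\Lip u+\|u\|).
\]
\end{proposition}

\begin{proof}
Put $T_M(w)=w_*(\Pi_{t(w),M}u_{t(w)})$ and define
\[
R_0u=\sum_M\ \sum_{1\le|w|\le M}T_M(w).
\]
Let $s\in S$. For $w\ne s^{-1}$ we have $t(sw)=t(w)$, hence $s_*T_M(w)=T_M(sw)$. Moreover
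\[
s_*T_M(s^{-1})-T_M(s)=(\Pi_{s,M}+s_*\Pi_{s^{-1},M})u_s .
\]
So the sums in $s_*R_0u-R_0u$ telescope, and Lemma \ref{l:proj}(1) gives $DR_0u=u+\mathcal Eu$, where
\[
(\mathcal Eu)_s=\sum_M\Big(\sum_{\substack{|w|=M+1\\ w\text{ begins with }s}}T_M(w)\ -\sum_{\substack{|w|=M\\ w\text{ does not begin with }s}}T_M(w)\Big).
\]
At a point $x$, this is a finite sum of terms $b(x)u_{t(w)}(w^{-1}x)$ with smooth matrix coefficients $b$, which we extend by zero on normal vectors. By Lemma \ref{l:proj}(2),(3), each coefficient has norm at most $\varepsilon\kappa^{-2M}$ and vanishes unless $w^{-1}x\in Z_{t(w)}$. By Lemma \ref{l:count}, the sum of the norms of the coefficients at $x$ is at most
\[
\sum_{M\ge1}C_1(\kappa^M+\kappa^{M+1})\,\varepsilon\kappa^{-2M}.
\]
Choose $\varepsilon$ so that this is at most $1/2$. Then $\|\mathcal Eu\|\le\frac12\|u\|$. Since $d_F$ is $F$-invariant and the coefficients are Lipschitz, also $\Lip\mathcal Eu\le\frac12\Lip u+C\|u\|$. Hence
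\[
\Lip\mathcal E^ku\le2^{-k}\Lip u+Ck2^{1-k}\|u\|,
\]
and $R=R_0\sum_{k\ge0}(-\mathcal E)^k$ has the required properties.
\end{proof}

\subsection{The conjugacy}

\begin{proposition}\label{p:suff}
A hyperconvex representation is $C^1$-structurally stable.
\end{proposition}

\begin{proof}
Let $g$ be an action $C^1$-close to $\rho$. We look for $h(x)=\exp_xV(x)$. For $t\in S^+$ and small $v\in T_yX$ put
\[
N_t(y,v)=\exp_{ty}^{-1}\big(g(t)(\exp_yv)\big)-dt(v).
\]
Let $\mathcal N(V)$ be the edge field with $\mathcal N(V)_t(x)=N_t(t^{-1}x,V(t^{-1}x))$ for $t\in S^+$. The equations $g(t)\circ h=h\circ t$ are equivalent to $DV=-\mathcal N(V)$.

When $g=\rho$, the map $N_t$ is smooth and vanishes to second order along the zero section. So, given $\theta>0$, the following holds for every small enough $\epsilon$ and every $g$ close enough to $\rho$: on the bundle of discs of radius $\epsilon$, the map $N_t$ is $\theta$-Lipschitz, and $|N_t(y,0)|\le\theta\epsilon$. Let $\mathcal V$ be the set of continuous vector fields with $\|V\|\le\epsilon$ and $\Lip V\le1/4$. It is complete for the supremum norm. For $V,V'\in\mathcal V$,
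\[
\|\mathcal N(V)\|\le C\theta\epsilon,\qquad\Lip\mathcal N(V)\le C\theta,\qquad\|\mathcal N(V)-\mathcal N(V')\|\le C\theta\|V-V'\|,
\]
with $C$ independent of $\theta$ and $\epsilon$. For small $\theta$, Proposition \ref{p:inverse} shows that $V\mapsto-R\mathcal N(V)$ is a contraction of $\mathcal V$. Its fixed point gives a continuous map $h$, at distance at most $\epsilon$ from the identity, with $h\circ w=g(w)\circ h$ for all $w$.

It remains to see that $h$ is injective. For small $\epsilon$, the map $(x,v)\mapsto\exp_xv-x-v$ is $\frac14$-Lipschitz on the disc bundle. Hence $h(x)=h(y)$ implies $|x-y|\le\frac53|V(x)-V(y)|$. But it also implies $h(wx)=h(wy)$ for all $w$, so
\[
d_F(x,y)\le\tfrac53\sup_w|V(wx)-V(wy)|\le\tfrac5{12}d_F(x,y),
\]
and $x=y$. By invariance of domain, $h$ is a homeomorphism.
\end{proof}

\section{Structurally stable groups are hyperconvex}\label{s:nec}

Throughout this section $\rho$ is $C^1$-structurally stable.

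\subsection{Hyperbolicity}

\begin{lemma}\label{l:generic}
For every action $g$ that is $C^1$-close to $\rho$, including $\rho$ itself, each $g(w)$ with $w\ne1$ has exactly $n+1$ fixed points, and the stabilizer in $F$ of each point is trivial or infinite cyclic.
\end{lemma}

\begin{proof}
In the irreducible variety $\SL(n+1,\C)^r$, the condition that a given $w\neq1$ has a repeated eigenvalue is Zariski closed. So is the condition that two given non-commuting elements have a common eigenvector. The Veronese groups satisfy none of these conditions. By Baire's theorem, there are representations arbitrarily near $\rho$ that satisfy none of them. These have the stated properties, which are invariant under topological conjugacy.
\end{proof}

\begin{proposition}\label{p:anosov}
The representation $\rho$ is Anosov.
\end{proposition}

\begin{proof}
Let $w=s_1\cdots s_k$ be cyclically reduced and not a proper power. By Lemma \ref{l:generic} it is diagonalizable. Suppose that two of its eigenvalues satisfy $\big|\log|\lambda'/\lambda|\big|<\varepsilon k$. We derive a contradiction when $\varepsilon$ is smaller than a constant independent of $w$. Theorem \ref{t:KP} then applies.

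Choose $c\in\C$ with $|c-1|\le2\varepsilon$ such that $c^k\lambda'/\lambda$ is a root of unity. Let $x$ be the eigenline of $\lambda$, and let $H$ be the invariant complementary hyperplane. Put $x_i=(s_1\cdots s_i)^{-1}x$ and $H_i=(s_1\cdots s_i)^{-1}H$. The stabilizer of $x$ is $\langle w\rangle$, so $x_1,\dots,x_k$ are distinct. View $X\setminus H_i$ as a vector space with origin $x_i$. Then $s_i$ maps the $i$-th space linearly to the $(i-1)$-th.

If $s_i\in S^+$, replace this generator near $x_i$ by $c\,s_i$. If $s_i^{-1}\in S^+$, replace it near $x_{i-1}$ by $c^{-1}s_i^{-1}$. No generator is changed twice at the same point, because $w$ is cyclically reduced. Cutting off the homotheties in sufficiently small balls, as in \cite{Fra}, we get an action $g$ whose $C^1$-distance to $\rho$ is $O(\varepsilon)$, uniformly in $w$.

Near $x$, the map $g(w)$ is the linear map $c^kw$, which has a root of unity as an eigenvalue. So a power of $g(w)$ fixes a disc pointwise, contradicting Lemma \ref{l:generic}.
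\end{proof}

\subsection{Transversality}
We use the Cayley tree of $F$, whose edges are the pairs $\{w,wt\}$ with $t\in S^+$. Each $\xi\in\partial F$ determines a ray from $1$.

\begin{proposition}\label{p:trans}
The representation $\rho$ is hyperconvex.
\end{proposition}

\begin{proof}
Assume on the contrary that $\sum_\xi m(x,\xi)>n$ for some $x$.

\smallskip\noindent
\emph{Claim.} There are distinct points $\xi_1,\dots,\xi_p$, and non-zero forms $\ell_i$ vanishing on $H^{m_i}(\xi_i)$, where $m_i=m(x,\xi_i)$, such that $\sum\ell_i=0$. Moreover, the ray to $\xi_1$ contains an edge $e$ that lies on none of the other rays and is not equivalent, under the stabilizer of $x$, to any other edge of the $p$ rays.

\smallskip
If the stabilizer is trivial, take any relation between the annihilators; one exists because their dimensions add up to more than $n$. If the stabilizer is $\langle\gamma\rangle$, then $x$ is an eigenline of $\gamma$. The two fixed points of $\gamma$ in $\partial F$ contribute exactly $n$ to the sum of multiplicities, and the corresponding annihilators span the annihilator of $x$. So there is a third point $\xi_1$ with $m(x,\xi_1)>0$, and a form defining $H^1(\xi_1)$ is a sum of forms from those two annihilators. The ray to $\xi_1$ eventually moves away from the axis of $\gamma$, while the other rays end in it. Any far enough edge will do, and the claim is proved.

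Write $e=\{w_0,w_0t\}$ with $t\in S^+$. Fix a matrix $b$ and a smooth function $\beta:X\to[0,1]$, which we also regard as a function on $\C^{n+1}\setminus\{0\}$. For small $\varepsilon>0$ define an action $G$ of $F$ on $\C^{n+1}\setminus\{0\}$ by
\[
G(t)v=t\big(v+\varepsilon\beta(v)\,bv\big),\qquad G(s)=s\quad(s\in S^+\setminus\{t\}).
\]
It induces an action on $X$ that tends to $\rho$ as $\varepsilon\to0$. So there are conjugacies $h$ tending to the identity. Choose unit vectors $v_1$ spanning $h(x)$ and tending to the vector $x$, and put $v_w=G(w)^{-1}v_1$.

The vector $v_w$ spans $h(w^{-1}x)$, which is uniformly close to $w^{-1}x$. Comparing norms one letter at a time, we get $\|v_w\|\le e^{a|w|/2}\|w^{-1}x\|$ for all $w$, once $\varepsilon$ is small. By Lemma \ref{l:est}(a),(b), for $w$ on the $i$-th ray,
\begin{equation}\label{e:tail}
\|\ell_i\circ w\|\,\|v_w\|\le Ce^{a|w|/2}\,\frac{\tau_{m_i}(w)}{\tau_{m_i-1}(w)}\le Ce^{-a|w|/2}.
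\end{equation}

Put $f_i(w)=\ell_i(wv_w)$. Then $\sum_if_i(1)=0$, and $f_i$ tends to $0$ along the $i$-th ray. The function $f_i$ changes only across edges of the form $\{w,wt\}$, where
\[
f_i(w)-f_i(wt)=\varepsilon\,\beta(v_{wt})\,\ell_i(wt\,b\,v_{wt}).
\]
Add these differences along all the rays, divide by $\varepsilon$, and let $\varepsilon\to0$. By \eqref{e:tail} and dominated convergence,
\[
\sum_{i}\ \sum_{\{w,wt\}\text{ on the $i$-th ray}}\pm\,\beta\big((wt)^{-1}x\big)\,\ell_i\big(wt\,b\,(wt)^{-1}x\big)=0,
\]
where the sign records the direction in which the edge is crossed. This series converges absolutely, uniformly in $\beta$.

Now let $\beta$ tend pointwise to the indicator function of the point $(w_0t)^{-1}x$. By the claim only the term of $e$ remains. So $\ell_1(w_0t\,b\,(w_0t)^{-1}x)=0$ for every matrix $b$, which is impossible.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t:main}.} Combine Propositions \ref{p:suff}, \ref{p:anosov} and \ref{p:trans}. \qed

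\medskip
\noindent\textbf{Proof of Theorem \ref{t:model}.}
The representations near a hyperconvex one are Anosov, and they are topologically conjugate to it by Proposition \ref{p:suff}. So they are hyperconvex by Lemma \ref{l:inv}. This proves (1). Part (2) follows from (1), Lemma \ref{l:inv} and Subsection \ref{s:ver}.

In (3), the ``if'' part follows from (1). Suppose that $\rho\in\mathcal S$ is not hyperconvex. As in the proof of Lemma \ref{l:indep}, there are distinct $\xi_i$ and integers $j_i$ with sum $n+1$ such that the subspaces $H^{j_i}(\xi_i)$ have a common point. This condition defines an analytic subset of the connected manifold $\mathcal S$. The subset is proper, since $\mathcal S$ contains a hyperconvex representation, so it has empty interior. By Lemma \ref{l:inv}, representations in $\mathcal S$ outside it are not topologically conjugate to $\rho$. \qed

\section{Topological rigidity in dimension two}\label{s:rig}

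From now on $n=2$, and $\rho,\rho'$ are Anosov and topologically conjugate by a homeomorphism $h$. We write $L(\xi)=H^1(\xi)$ and $p(\xi)=H^2(\xi)$. Primes refer to $\rho'$.

\subsection{Three concurrent lines give a modulus}

\begin{lemma}\label{l:mod}
Let $\xi_1,\xi_2,\xi_3$ be distinct, and suppose that their limit lines have a common point $x$. Let $u$ and $v$ run over the prefixes of $\xi_1$ and $\xi_2$, respectively. Then
\[
\liminf_{|u|\to\infty}\frac{\phi'(u)}{\phi(u)}\le\limsup_{|v|\to\infty}\frac{\phi'(v)}{\phi(v)} .
\]
\end{lemma}

\begin{proof}
By transversality the three lines are distinct and $x\ne p(\xi_i)$. Let $\xi$ be $\xi_1$ or $\xi_2$, let $w$ be a prefix of $\xi$, and let $z$ be near $x$. Put $\ell_z=d(z,L(\xi))$. By Lemma \ref{l:est}(a),(b),
\[
\|w^{-1}z\|\asymp\max\{\tau_0(w)\ell_z,\ \tau_1(w)\}.
\]
Together with \eqref{e:form}, this gives
\[
d\big(w^{-1}z,L(w^{-1}\xi)\big)\asymp\frac{\tau_0(w)\ell_z}{\|w^{-1}z\|}\asymp\min\{1,e^{\phi(w)}\ell_z\}.
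\]
If $z\in L(\xi_3)$, then $\ell_z\asymp d(z,x)$. The same formulas hold for $\rho'$ at $hz$.

The maps $h^{\pm1}$ are equivariant and uniformly continuous, and they match the limit lines by Lemma \ref{l:inv}. So for any sequence $z_k\to x$ in $L(\xi_3)\setminus\{x\}$, and any prefixes $w_k$ of $\xi$,
\begin{equation}\label{e:iff}
e^{\phi(w_k)}d(z_k,x)\to0\iff e^{\phi'(w_k)}d(hz_k,hx)\to0 .
\end{equation}

Let $0<\theta<1$. Let $v_k$ be the prefix of $\xi_2$ of length $k$, and choose prefixes $u_k$ of $\xi_1$ with $\phi(u_k)=\theta\phi(v_k)+O(1)$. Choose $z_k\in L(\xi_3)$ with $d(z_k,x)=e^{-\phi(v_k)}$. Applying \eqref{e:iff} to all subsequences, we see that $e^{\phi'(v_k)}d(hz_k,hx)$ is bounded away from $0$, while $e^{\phi'(u_k)}d(hz_k,hx)\to0$. So $\phi'(u_k)\le\phi'(v_k)$ for large $k$. Divide by $\phi(v_k)$, let $k\to\infty$, and then let $\theta\to1$.
\end{proof}

\subsection{Large blocks give concurrent lines}
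For a block $\A$, let $\A^\infty\subset\partial F$ be the set of infinite products of elements of $\A$. Let $\A^{-\infty}$ be the same set for the block of inverses. These are disjoint compact sets.

\begin{lemma}\label{l:pack}
If $\sum_{w\in\A}e^{-2\phi(w)}>e^{2C_0}$, then there are $\zeta\in\A^{-\infty}$ and distinct $\xi,\eta\in\A^\infty$ whose limit lines are concurrent.
\end{lemma}

\begin{proof}
Let $\Delta(\zeta,\xi,\eta)$ be the modulus of the determinant of three unit forms defining the three lines, and assume that it never vanishes on such triples. By compactness it is bounded away from $0$ when $\xi$ and $\eta$ begin with different elements of $\A$.

Let $u$ be a product of elements of $\A$. Composing the three forms with $u$ preserves their determinant. By \eqref{e:form}, it divides the norm of a form defining $L(u\xi)$ by about $\tau_0(u)$. By \eqref{e:form} for $u^{-1}$, it multiplies the norm of a form defining $L(\zeta)$ by about $\tau_0(u^{-1})$. Hence
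\[
\Delta(\zeta,u\xi,u\eta)\asymp e^{-\phi(u)}\Delta(u^{-1}\zeta,\xi,\eta),\qquad u^{-1}\zeta\in\A^{-\infty}.
\]

Fix $\zeta$ and $\xi$. For each product $w$ of $k$ elements of $\A$, let $P_w=L(\zeta)\cap L(w\xi)$. Given two distinct such products $w,w'$, let $u$ be their longest common initial product. Restricting the forms to $L(\zeta)$ gives the first inequality below, and \eqref{e:add} gives the last:
\[
d(P_w,P_{w'})\ge\Delta(\zeta,w\xi,w'\xi)\ge c\,e^{-\phi(u)}\ge c'\max\{e^{-\phi(w)},e^{-\phi(w')}\}.
\]
Here $c,c'>0$ do not depend on $k$. So the discs in $L(\zeta)$ with centres $P_w$ and radii $c'e^{-\phi(w)}/2$ are disjoint. Comparing areas, $\sum_we^{-2\phi(w)}$ is bounded independently of $k$. But by \eqref{e:add} this sum is at least $\big(e^{-2C_0}\sum_\A e^{-2\phi}\big)^k$, which is unbounded.
\end{proof}

\subsection{The Jordan projections}
Put
\[
\mu(w)=\big(\phi(w),\phi(w^{-1}),\phi'(w),\phi'(w^{-1})\big)\in\R^4,\qquad J(w)=\lim_{k\to\infty}\mu(w^k)/k .
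\]
The vector $J(w)$ is the Jordan projection of $(\rho(w),\rho'(w))$, written in terms of the simple roots. The map $\mu$ is additive on reduced products up to a bounded error, and each of its coordinates is comparable with $|w|$ for long $w$. Let $W\subset\R^4$ be the linear span of $J(F)$, and let
\[
q(v)=v_1v_4-v_2v_3 .
\]

\begin{proposition}\label{p:quad}
If $\delta(\rho)>2$, then $q$ vanishes on $W$.
\end{proposition}

\begin{proof}
Fix $s$ with $2<s<\delta(\rho)$. Sort the reduced words of length $k$ by their first letter, their last letter and the integer part of $\mu$. There are $O(k^4)$ classes. So for infinitely many $k$ there is a class $\mathcal B_k$ with at least $e^{s\phi(w)}$ elements, for some $w\in\mathcal B_k$; otherwise $\delta(\rho)\le s$. Passing to a subsequence, we have $\mu(w)=kv+o(k)$ uniformly on $\mathcal B_k$, for a vector $v$ with positive coordinates. Then $\#\mathcal B_k\ge e^{skv_1+o(k)}$.

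Choose cyclically reduced words $\gamma_1,\dots,\gamma_d$ such that the $J(\gamma_i)$ form a basis of $W$. Let $\theta_1,\dots,\theta_d>0$ be so small that the vector $v^*=v+\sum\theta_iJ(\gamma_i)$ satisfies $2v^*_1<sv_1$. We claim that $q(v^*)=0$.

Append to each word of $\mathcal B_k$ the powers $\gamma_1^{\lfloor\theta_1k\rfloor},\dots,\gamma_d^{\lfloor\theta_dk\rfloor}$. Insert single letters between the factors and at the end, the same for all words, so that the result is a block $\A_k$. This is possible because $S$ has at least four letters. On $\A_k$ we have $\mu=kv^*+o(k)$, so
\[
\sum_{w\in\A_k}e^{-2\phi(w)}\ge e^{k(sv_1-2v_1^*)+o(k)}\to\infty .
\]
For large $k$, Lemma \ref{l:pack} gives concurrent limit lines $L(\zeta),L(\xi),L(\eta)$ with $\zeta\in\A_k^{-\infty}$ and $\xi,\eta\in\A_k^\infty$. Along the prefixes of $\xi$, all limit values of $\phi'/\phi$ are $v^*_3/v^*_1+o(1)$ as $k\to\infty$. Along the prefixes of $\zeta$ they are $v^*_4/v^*_2+o(1)$. Applying Lemma \ref{l:mod} in both orders gives $v^*_3/v^*_1=v^*_4/v^*_2$, which is the claim.

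Thus the polynomial $y\mapsto q(v+y)$ vanishes on a non-empty open subset of $W$, hence on $W$. So does its quadratic part, which is $q$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t:rigid}.}
We use Benoist's theorem \cite{Ben}: the Jordan projections of a Zariski dense subgroup of a connected semisimple real algebraic group span the Cartan subspace. By Proposition \ref{p:quad} we have $W\ne\R^4$. So $(\rho,\rho')(F)$ is not Zariski dense in $\PSL(3,\C)\times\PSL(3,\C)$.

Its Zariski closure projects onto both simple factors. By Goursat's lemma, the closure is the graph of an automorphism $\alpha$ of the real Lie group $\PSL(3,\C)$, and $\rho'=\alpha\circ\rho$. Up to an inner automorphism and complex conjugation, $\alpha$ is either the identity or the inverse transpose.

In the second case $\phi'(w)=\phi(w^{-1})$ up to a bounded error. Benoist's theorem for $\rho$ then gives $W=\{(y,z,z,y):y,z\in\R\}$. On this space $q=y^2-z^2$ does not vanish identically, which contradicts Proposition \ref{p:quad}. \qed

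\medskip
\noindent\textbf{Proof of Corollary \ref{c:open}.}
By Lemma \ref{l:tw} and the lower semicontinuity of $\delta$, a neighbourhood of some $\rho_\theta$ consists of Anosov complex Kleinian groups with $\delta>2$. The Zariski dense representations are dense. So every non-empty open set contains two of them that are not conjugate in $\PSL(3,\C)$, even after complex conjugation. Inside our neighbourhood, Theorem \ref{t:rigid} shows that two such representations are not topologically conjugate. Hence no representation in it is topologically conjugate to all nearby ones.

Finally let $s<2$. By Subsection \ref{s:ver} there is a Veronese group with $\delta>s$. All nearby representations have $\delta>s$, and they are topologically conjugate to each other by Theorem \ref{t:model}. Among them there are again two Zariski dense ones that are not conjugate, even after complex conjugation. \qed

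\begin{thebibliography}{99}

\bibitem{BCNS} W. Barrera, A. Cano, J. P. Navarrete, J. Seade, \emph{Discrete parabolic groups in $\PSL(3,\C)$}, Linear Algebra Appl. 653 (2022).

\bibitem{BCNS2} W. Barrera, A. Cano, J. P. Navarrete, J. Seade, \emph{Asymptotic flag geometry of complex Kleinian groups in $\P^2$}, arXiv:2608.22641.

\bibitem{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997), 1--47.

\bibitem{BJ} C. J. Bishop, P. W. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997), 1--39.

\bibitem{BPS} J. Bochi, R. Potrie, A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019), 3343--3414.

\bibitem{Chu} V. Chuckrow, \emph{On Schottky groups with applications to Kleinian groups}, Ann. of Math. 88 (1968), 47--61.

\bibitem{DK} F. Dal'Bo, I. Kim, \emph{A criterion of conjugacy for Zariski dense subgroups}, C. R. Acad. Sci. Paris S\'er. I 330 (2000), 647--650.

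\bibitem{DKLZ} N.-B. Dang, M. Kapovich, M. Lyubich, S. Zhao, \emph{Equidistribution of currents under Anosov group actions}, arXiv:2607.22920.

\bibitem{FPV} J. Farre, B. Pozzetti, G. Viaggi, \emph{Topological and geometric restrictions on hyperconvex representations}, preprint, 2024.

\bibitem{Fra} J. Franks, \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. 158 (1971), 301--308.

\bibitem{GW} O. Guichard, A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

\bibitem{KKL} M. Kapovich, S. Kim, J. Lee, \emph{Structural stability of meandering-hyperbolic group actions}, arXiv:1904.06921.

\bibitem{KP} F. Kassel, R. Potrie, \emph{Eigenvalue gaps for hyperbolic groups and semigroups}, J. Mod. Dyn. 18 (2022), 161--208.

\bibitem{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006), 51--114.

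\bibitem{Man} R. Ma\~n\'e, \emph{A proof of the $C^1$ stability conjecture}, Publ. Math. IH\'ES 66 (1987), 161--210.

\bibitem{Pal} J. Palis, \emph{A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque 51 (1978), 335--346.

\bibitem{PSW} B. Pozzetti, A. Sambarino, A. Wienhard, \emph{Conformality for a robust class of non-conformal attractors}, J. Reine Angew. Math. 774 (2021), 1--51.

\bibitem{Rob} J. W. Robbin, \emph{A structural stability theorem}, Ann. of Math. 94 (1971), 447--493.

\bibitem{Robs} C. Robinson, \emph{Structural stability of $C^1$ diffeomorphisms}, J. Differential Equations 22 (1976), 28--73.

\bibitem{Sul} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II: Structural stability implies hyperbolicity for Kleinian groups}, Acta Math. 155 (1985), 243--260.

\bibitem{Tso} K. Tsouvalas, \emph{Robust quasi-isometric embeddings of virtually free groups}, arXiv:2603.25098.

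\end{thebibliography}

\end{document}
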